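\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{hyp}[theo]{Hypothesis}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\sM}{\mathsf M}
\newcommand{\sS}{\mathsf S}
\newcommand{\sE}{\mathsf E}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\HS}{\mathrm{HS}}
\newenvironment{pf}{\noindent\textbf{Proof.}}{\hfill$\square$\medskip}

\begin{document}
\title{Almost sure fractal Weyl law for several convex obstacles in dimension 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
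We study the Dirichlet resonances of three or more strictly convex planar obstacles which satisfy the no-eclipse condition and whose boundaries are perturbed by a smooth random Fourier series. We prove that, almost surely, (a) the essential spectral gap equals half the classical escape rate, and (b) in each deeper strip $\im\lambda>-A$ the number of resonances with real part at most $T$ is $T^{1+d(A)+o(1)}$, for an explicit function $d$. For large $A$ the exponent is the one conjectured by Lu, Sridhar and Zworski.
\end{abstract}

\tableofcontents

\section{Introduction}

Since the work of J.~Sj\"ostrand \cite{Sj1}, the number of resonances of a chaotic scattering system near the real axis is known to be bounded in terms of the dimension of the trapped set. Let $N_A(T)$ count the resonances with $1\le\re\lambda\le T$ and $\im\lambda>-A$. For several convex obstacles in the plane, with a trapped set of dimension $1+2\delta$, S.~Nonnenmacher, J.~Sj\"ostrand and M.~Zworski \cite{NSZ} proved that
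\begin{equation}\label{nsz}
N_A(T+1)-N_A(T)\le C_A T^{\delta}.
\end{equation}
From computations for three discs, W.~Lu, S.~Sridhar and M.~Zworski \cite{LSZ} had conjectured the \emph{fractal Weyl law}: for $A$ large enough,
\begin{equation}\label{conj}
\log N_A(T)/\log T\longrightarrow 1+\delta .
\end{equation}
They also saw resonances accumulate near $\im\lambda=-\gamma/2$, where $\gamma$ is the classical escape rate. For hyperbolic surfaces, D.~Jakobson and F.~Naud \cite{JN} conjectured that this line is the edge of the spectrum.

Lower bounds are difficult because the problem is not selfadjoint. The lower bounds we know for obstacles or surfaces with a fractal trapped set \cite{GZ,Pe,Sc} grow at most linearly in $T$. The conjectured exponent has been reached in a Walsh model \cite{NZ1}. On the other side, planar obstacles have a positive essential gap \cite{Ik,Va}, and for hyperbolic surfaces the upper bound has been improved in thin strips \cite{Na,Dy,Cu,So}.

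In \cite{BM}, following M.~Hager \cite{Ha}, W.~Bordeaux Montrieux showed that a random Fourier series restores the Weyl law for non-selfadjoint systems on the circle. He reduces the problem to a holomorphic determinant by a Grushin problem, uses the Gaussian coefficients to keep this determinant away from zero, and gets an almost sure statement by a dyadic decomposition and the Borel--Cantelli lemma. Extensions to higher dimension, which use the symmetry of the operator, are in \cite{Sj2,BMS}.

Here we apply this scheme to the shape of the obstacles. We obtain (\ref{conj}) almost surely, and we find the exponent at every depth $A\ne\gamma/2$. We also borrow four ideas from elsewhere. Separating trajectories by moving the boundary near one reflection point is classical \cite{PS}. Random phases along long trajectories are used in \cite{Go,IV}. Large deviations enter eigenvalue counting in \cite{An}. Trajectories that exchange branches at a close encounter come from \cite{SR}.

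\section{Statement of the results}

\paragraph{The obstacles.}
Let $q\ge3$. We describe convex bodies $\cO_1,\dots,\cO_q\subset\R^2$ by their support functions $H=(H_1,\dots,H_q)\in C^\infty(S^1)^q$, and we parametrize each boundary by the angle of its normal.

\begin{hyp}\label{h1}
We have $H_j+H_j''>0$, and $\cO_j$ does not meet the convex hull of $\cO_i\cup\cO_k$ when $j\notin\{i,k\}$.
\end{hyp}

Such an $H$ is called \emph{admissible}. The resonances are the poles, counted with multiplicity, of the continuation to $\re\lambda>0$ of the exterior Dirichlet resolvent $(-\Delta-\lambda^2)^{-1}$.

Let $P(s)$ be the topological pressure, for the billiard flow on its trapped set, of $-s$ times the unstable expansion rate. The function $P$ is analytic, convex and decreasing. We have $P(\delta)=0$, $0<\delta<1$, and $\gamma=-P(1)$. For $\delta\le s\le1$ put
\begin{equation}\label{param}
\chi_s=-P'(s),\qquad A_s=\frac{(1-s)\chi_s-P(s)}2,\qquad d_s=s+\frac{P(s)}{\chi_s}.
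\end{equation}
The number $d_s>0$ is the entropy of the equilibrium state divided by its Lyapunov exponent $\chi_s$. If $P''>0$, then $A_s$ and $d_s$ decrease strictly with $s$, and $A_1=\gamma/2$. We then define a continuous nondecreasing function on $[\gamma/2,\infty)$ by
\[
d(A_s)=d_s\quad(\delta\le s\le 1),\qquad d(A)=\delta\quad(A\ge A_\delta).
\]

\paragraph{The random perturbation.}
Let $(e_k)_{k\in\mathbb Z}$ be the real orthonormal trigonometric basis, with $e_k$ of degree $|k|$. Fix an admissible $H^0$ and put
\begin{equation}
H_j=H_j^0+\sum_{k\in\mathbb Z}\sigma_k\,\omega_{j,k}\,e_k .
\end{equation}

\begin{hyp}\label{h2}
The $\omega_{j,k}$ are independent real standard Gaussian variables. All $\sigma_k$ are positive, and $\sigma_k=|k|^{-\rho_k}$ for large $|k|$, where $\rho_k\to\infty$ and $\rho_k=o(\log\log|k|)$.
\end{hyp}

The law of $H$ has full support in $C^\infty$. If all the $\sigma_k$ are multiplied by a small constant, $H$ is admissible with probability close to 1.

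\begin{prop}\label{p0}
Almost surely $H$ is smooth, and $P''>0$ if $H$ is admissible.
\end{prop}
\begin{pf}
Smoothness follows from $\E\sum|k|^n\sigma_k|\omega_{j,k}|<\infty$. If $P''$ vanishes somewhere, all closed orbits have the same Lyapunov exponent \cite{PP}. The exponent $\chi$ of the orbit bouncing between $\cO_1$ and $\cO_3$ satisfies $\cosh^2(l\chi)=(1+l/r_1)(1+l/r_3)$, where $l$ is the distance and $r_1,r_3$ are the radii of curvature. Adding a constant $z$ to $H_3$ replaces $(l,r_3)$ by $(l-z,r_3+z)$. So $\chi$ is a nonconstant analytic function of $z$, while the orbit between $\cO_1$ and $\cO_2$ does not change.
\end{pf}

\paragraph{Asymptotics of the resonances.}
We first have upper bounds.

\begin{theo}\label{t1}
Under Hypothesis \ref{h2}, the following holds almost surely on the event that $H$ is admissible.\\
(a) For $A<\gamma/2$, the function $N_A$ is bounded.\\
(b) For $A>\gamma/2$, we have $N_A(T+1)-N_A(T)\le T^{d(A)+o(1)}$.
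\end{theo}

The main theorem says that they are attained.

\begin{theo}\label{t2}
Under Hypothesis \ref{h2}, almost surely on the event that $H$ is admissible,
\[
\lim_{T\to\infty}\frac{\log N_A(T)}{\log T}=1+d(A)\qquad\text{for every }A>\gamma/2 .
\]
In particular (\ref{conj}) holds exactly when $A\ge(1-\delta)\chi_\delta/2$.
\end{theo}

As $A$ decreases to $\gamma/2$, $d(A)$ tends to the partial information dimension $1-\gamma/\chi_1$, which is smaller than $\delta$. These theorems give exponents and not leading constants. They make no claim about a prescribed configuration, such as three exact discs.

The proof goes as follows. The random coefficients keep the resolvent from being very large (Section \ref{s4}). Hence, at long times, the propagator is close to an operator whose rank is the number of resonances. A Grushin reduction writes the same propagator as a sum over trajectories, from which the slowly expanding ones are removed by a correction of rank about $T^{d_s}$ (Section \ref{s5}). Second moments then give Theorem \ref{t1} (Sections \ref{s6} and \ref{s7}). In Section \ref{s8} we show that the remaining sum has a rank much larger than that of the correction. Theorem \ref{t2} follows in Section \ref{s9}.

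\paragraph{Notation.}
We let $T$ run through large powers of 2 and put
\[
L=\log T,\qquad m_0=L^{0.55},\qquad m_1=L^{0.6},\qquad m=\lfloor L^{0.9}\rfloor .
\]
Unless we say otherwise, $\re\lambda\asymp T$ and $\im\lambda=O(1)$. A quantity is \emph{negligible} if it is $O(T^{-N})$, where $N$ is fixed but can be made as large as needed by keeping enough terms in the expansions. We write $\equiv$ for equality up to negligible terms. The exponents $C$ in bounds $T^C$ do not depend on $N$.

\section{Preliminary results and WKB expansions}

A \emph{word} is a sequence $w=w_0\dots w_n$ in $\{1,\dots,q\}$ with $w_i\neq w_{i+1}$. Its length is $|w|=n$, and it is trivial if $n=0$. We write $\bar w$ for its reversal and $w^\circ=w_1\dots w_{n-1}$. In a product $ww'$, the last letter of $w$ is identified with the first letter of $w'$.

Let $\ell_w$ be the least length of a polygonal line with vertices $x_i\in\cO_{w_i}$. The minimizer is a billiard trajectory which is normal to the boundary at both ends. Its \emph{bounces} are the pairs $(x_i,\theta_i)$, where $\theta_i$ is the angle with the normal, and $\cos\theta_i\ge c$. The first variation when $H$ moves in a direction $f$ is
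\begin{equation}\label{var}
\partial_f\ell_w=-f(x_0)-f(x_n)-2\sum_{0<i<n}f(x_i)\cos\theta_i .
\end{equation}
Let $J_w$ be the expansion along this trajectory of an initially flat front. Let $\ell_w(x,y)$ be the least length when the first vertex $y$ and the last vertex $x$ are prescribed. We use the following standard facts \cite{Ik,Bu,PS,PP}. They are locally uniform in $H$.

\begin{itemize}
\item[(D1)] We have $\ell_{ww'}=\ell_w+\ell_{w'}+O(1)$, $J_{ww'}\asymp J_wJ_{w'}$, $J_{\bar w}\asymp J_w$, $\ell_w\asymp|w|$ and $1+\log J_w\asymp1+|w|$.
\item[(D2)] Consider bounces of two words on the same obstacle. Let $c',c''$ be the longest words along which they agree before and after these bounces. The distance between the bounces is $O(J_{c'}^{-1}+J_{c''}^{-1})$, and a term may be dropped if both words end on that side. The distance is at least $cJ_{c'}^{-1}$ if the words have different letters just before $c'$, and likewise for $c''$. Two consecutive positions determine a bounce in a bi-Lipschitz way.
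\item[(D3)] The derivatives of $\ell_w(x,y)$ are bounded uniformly in $w$, and the mixed ones are $O(J_w^{-1})$. If the end segments are uniformly transversal, then $|\partial_x\partial_y\ell_w|\asymp J_w^{-1}$. The function $\ell_{w'}(x,\cdot)+\ell_w(\cdot,y)$ has a uniformly nondegenerate minimum at the reflection point.
\item[(D4)] There is a Gibbs measure $\mu_s$ on sequences with $\mu_s(w)\asymp J_w^{-s}e^{-P(s)\ell_w}$. Up to $O(1)$, the quantity $Y(w)=\ell_w-\chi_s^{-1}\log J_w$ is a centred Birkhoff sum for $\mu_s$. It satisfies the central limit theorem, with positive variance if $P''>0$. The pressure and its derivatives are continuous in $H$.
\end{itemize}

With $\kappa=(1-s)\chi_s$, (D4) and (\ref{param}) give, for $\delta\le s\le1$,
\begin{equation}\label{gibbs}
J_w^{-1}e^{2A_s\ell_w}\asymp\mu_s(w)e^{\kappa Y(w)},\qquad
\mu_s(w)\asymp J_w^{-d_s}e^{|P(s)|Y(w)} .
\end{equation}

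\begin{lemma}\label{cross}
For $c$ long, the quantity $\ell_{acb}+\ell_{a'cb'}-\ell_{acb'}-\ell_{a'cb}$ is $O(J_c^{-1})$. Its modulus is $\asymp J_c^{-1}$ if $a,a'$ have different letters next to $c$ and so do $b,b'$.
\end{lemma}
\begin{pf}
Remove a large fixed number of letters from each end of $c$, leaving $\tilde c$. Each of the four lengths is the minimum of $\varphi_i(y)+\ell_{\tilde c}(x,y)+\psi_j(x)$ over a product of two short arcs, where $i,j\in\{0,1\}$. Interpolate linearly in $i$ and $j$. The mixed derivative of the minimum in $(i,j)$ is $-(\varphi_1-\varphi_0)'(\psi_1-\psi_0)'$ times the off-diagonal entry of the inverse Hessian. By (D3), this entry has modulus $\asymp J_c^{-1}$. When the letters differ, the other two factors are bounded away from zero, since they compare the directions of rays with different itineraries. Integrate in $i$ and $j$.
\end{pf}

Let $P_k(\lambda)$ be the outgoing Poisson operator of the single obstacle $\cO_k$. Define $M(\lambda)$ on $L^2(S^1)^q$ by $M_{jj}=0$ and $M_{jk}g=-(P_kg)|_{\partial\cO_j}$. We take the following from \cite[\S6]{NSZ}, which builds on \cite{Ge,SV}.

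\begin{itemize}
\item[(M1)] The cutoff resolvents of the single obstacles, the $P_k$ and $M$ are holomorphic and polynomially bounded in $T$. The operator $M$ is smoothing, with polynomial bounds. The resonances are the zeros of $\det(1-M)$, with the same multiplicities.
\item[(M2)] The semiclassical wave front relation of $M_{jk}$ consists of points $(x,\xi;y,\eta)$ such that the segment from $y$ to $x$ avoids the interior of $\cO_k$, and $\eta,\xi$ are the tangential components of its direction.
\item[(M3)] Where this segment is exterior and transversal to both obstacles, the kernel of $M_{jk}$ has an expansion $\lambda^{1/2}e^{i\lambda|x-y|}\sum\lambda^{-n}a_n(x,y)$, with the amplitudes of geometric optics.
\end{itemize}

These statements involve countably many constants, each a measurable function of $H$. By Lusin's theorem and Proposition \ref{p0}, it suffices to prove the theorems on the event $H\in\cC$. Here $\cC\subset C^\infty$ is a compact set of admissible $H$ with $P''>0$, on which each constant is bounded.

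Let $\widehat M$ be given by the truncated expansion in (M3), multiplied by a cutoff in $(x,y)$. The cutoff is supported on exterior transversal segments. It equals 1 near the middle segment of every billiard trajectory made of three segments. Put $M_w=M_{w_nw_{n-1}}\cdots M_{w_1w_0}$, and define $\widehat M_w$ in the same way.

We have $\|\widehat M\|=O(1)$. For $|w|=O(L)$, the WKB expansion for iterated reflections \cite{Ik,Bu,NZ2} reads
\begin{equation}\label{wkb}
\widehat M_w(x,y)\equiv\lambda^{1/2}e^{i\lambda\ell_w(x,y)}\sum_n\lambda^{-n}a_{w,n}(x,y).
\end{equation}
Every derivative of $a_{w,n}$, in $x$, $y$ or the shape, is $O(J_w^{-1/2})$ times a power of $|w|$. Where the cutoffs equal 1, we have $|a_{w,0}|\asymp J_w^{-1/2}$. Derivatives in the shape also cost only powers of $|w|$ in (D3).

\begin{lemma}\label{hat}
For $3\le|w|=O(L)$ we have $M_w\equiv M_{w_nw_{n-1}}\widehat M_{w^\circ}M_{w_1w_0}$.
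\end{lemma}
\begin{pf}
Two consecutive segments in the relation (M2) either obey the reflection law or are aligned. Hypothesis \ref{h1} excludes alignment. Hence $X(M-\widehat M)X'\equiv0$ for $X,X'\in\{M,\widehat M\}$, block by block. Replace the inner factors one at a time, starting from the right. By induction on $|w|$ this gives $\|M_w\|\le T^CC^{|w|}$, and then the claim.
\end{pf}

We have $\|\widehat M\|\le Ce^{-c\,\im\lambda}$ for $\im\lambda\ge0$. So $Z(\lambda)=(1-M(\lambda))^{-1}$ is $O(T^C)$ for $\im\lambda\ge c_0-1$, if $c_0$ is a large constant.

\begin{lemma}\label{rank}
If $J_w\asymp T$, then $\widehat M_w$ has rank $O(L)$ up to a negligible operator.
\end{lemma}
\begin{pf}
Write $w=w'w''$ with $J_{w'}\asymp T^{2/3}$, and fix $y_0$. By (\ref{wkb}),
\[
\widehat M_{w'}(z,y)\equiv e^{i\lambda\ell_{w'}(z,y_0)}b(z,y),\qquad b=a\,e^{i\lambda r},
\]
where $\partial_z^kr=O(T^{-2/3})$ for $k\ge1$. Each $z$-derivative of $b$ therefore costs $T^{1/3}$, and stationary phase in $z$ applies to $\widehat M_{w''}\widehat M_{w'}$. It gives a finite sum $\sum_kc_k(x)\,\partial_z^kb(z(x),y)$.

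By (D3), $z(x)$ stays in an interval of length $O(T^{-1/3})$, on which $\lambda r$ varies by $O(1)$. On this interval, expand $a$ and $r$ to a fixed order and the exponential to order $L$. Then $\partial_z^kb$ is a polynomial in $z$ of degree $O(L)$, up to a negligible error.
\end{pf}

\section{Holomorphy properties and a bound on the resolvent}\label{s4}

Fix $A>0$ and put $\mathcal R_T=[T/2,3T]+i[-A-2,c_0+2]$.

\begin{prop}\label{wegner}
There is a deterministic $K_0=K_0(T)\ge1$ with $K_0=o(\log L)$ such that, almost surely on $\{H\in\cC\}$, for all large $T$,
\[
\int_{\mathcal R_T}\|Z(\lambda)\|^{1/2}\,d^2\lambda\le T^{K_0/2}.
\]
\end{prop}
\begin{pf}
Since $Z=1+ZM$ and $M$ is smoothing, $\|Z\|\le2+T^C\max\|Ze\|$. Here $e$ runs over the trigonometric basis functions of degree at most $T^C$. Fix such an $e$.

Let $u=\sum_jP_j(Ze)_j$ be the outgoing solution with boundary value $e$, and put
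\[
\psi=\partial_\nu u,\qquad \phi=\int e\,\psi\,d\sigma .
\]
Green's formula expresses $P_j(Ze)_j$ by the layer potentials of $e$ and $\psi$ on $\partial\cO_j$. Together with $Ze=e+MZe$, this gives
\begin{equation}\label{reg}
\|Ze\|+\|\psi\|_{C^1}\le T^C(1+\|\psi\|_\infty).
\end{equation}
When $H$ moves in the direction $f$, the boundary has normal velocity $f$ and tangential velocity $f'$. For $\im\lambda>0$ we have $\phi=-\int(\nabla u\cdot\nabla u-\lambda^2u^2)$. Differentiating and continuing in $\lambda$, we get Hadamard's formula
\[
\partial_f\phi=\int\Big(f\big((\partial_\sigma e)^2-\lambda^2e^2-\psi^2\big)-2f'\psi\,\partial_\sigma e\Big)d\sigma .
\]
By (\ref{reg}), $\|\psi\|_\infty^2$ is at most $T^C(1+\max_f|\int f\psi^2d\sigma|)$, where $f$ runs over the basis functions of degree at most $T^C$. Choose $C_1$ such that $|\phi|\le T^{C_1}/2$ when $\im\lambda=c_0$. Since $|\phi-T^{C_1}|\le T^C(1+\|\psi\|_\infty)$ everywhere, we obtain
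\begin{equation}\label{logder}
\|\psi\|_\infty\le T^C\Big(1+\max_f\Big|\frac{\partial_f\phi}{\phi-T^{C_1}}\Big|\Big).
\end{equation}

Fix $f$ and $H\in\cC$. Pull the single-obstacle problems for $H+zf$ back to fixed domains. By (M1) and a Neumann series, $M$ is holomorphic in $(\lambda,z)$ for $|z|\le4T^{-C_2}$, with polynomial bounds in trace norm, on any fixed strip in $\lambda$. So the functions $\det(1-M)$ and $(\phi-T^{C_1})\det(1-M)$ are holomorphic and bounded by $e^X$, where $X=T^C$. Their moduli are at least $e^{-X}$ when $z=0$ and $\im\lambda=c_0$.

Let $F$ be either function, and put $X_\lambda=1+X-\log|F(\lambda,0)|$. Subharmonicity gives $\int_{\mathcal R_T}X_\lambda\le T^C$. By the inequalities of Jensen and Borel--Carath\'eodory, for $|z|\le T^{-C_2}$ the function $\partial_zF/F$ is a sum of $O(X_\lambda)$ terms $(z-z_j)^{-1}$, plus $O(T^{C_2}X_\lambda)$. Hence
\[
\int_{\mathcal R_T}\int_{-T^{-C_2}}^{T^{-C_2}}|\partial_zF/F|^{1/2}\,dz\,d^2\lambda\le T^C .
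\]
Now condition on all coefficients of $H$ except that of $f$. The values of this coefficient for which $H\in\cC$ are covered by $T^C$ intervals of the above kind. Its density is at most $T^{o(\log L)}$ by Hypothesis \ref{h2}. With (\ref{reg}) and (\ref{logder}), we find
\[
\E\,1_{\cC}\int_{\mathcal R_T}\|Z\|^{1/2}\le T^{o(\log L)}.
\]
Markov's inequality and the Borel--Cantelli lemma finish the proof.
\end{pf}

The same bounds on $\det(1-M)$ show that $\mathcal R_T$ contains at most $T^C$ resonances. We will also need to choose low rank parts holomorphically.

\begin{lemma}\label{proj}
Let $F(\lambda)$ be a holomorphic family of operators of norm $O(T^C)$ on a fixed neighbourhood of a set $D$ of diameter $O(L)$. Suppose that each $F(\lambda)$ is within $\varepsilon$ of an operator of rank $r$. Then there is an orthogonal projection $\Pi$ of rank at most $rL^5$ such that $\|(1-\Pi)F\|\le C\varepsilon+e^{-cL^2}$ on $D$.
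\end{lemma}
\begin{pf}
Cover $D$ by $O(L^2)$ small discs. On the doubled circles, evaluate Cauchy's formula by the trapezoidal rule with $\lceil L^2\rceil$ nodes. Let $\Pi$ project onto the sum of the ranges of the approximating operators at all the nodes.
\end{pf}

\section{Grushin problem for the perturbed obstacles}\label{s5}

Fix $s\le1$ and assume that $\delta<s$ on $\cC$.

For $|k|\le\exp(L^{0.95})$ we have $\sigma_k\ge T^{-o(1)}$. So, in law, $H=H^\flat+\zeta$, where $\zeta$ is independent of $H^\flat$ and has independent coefficients $\mathcal N(0,T^{-0.2})$ on these modes. Let $|\zeta|$ be its $L^2$ norm. The event $|\zeta|\le T^{-0.08}$ has probability $1-O(\exp(-T^{0.03}))$.

Until the end of Section \ref{s8}, we condition on an $H^\flat$ which differs from a point of $\cC$ by such a $\zeta$. \emph{All expectations in $\zeta$ are restricted to $|\zeta|\le T^{-0.08}$.} The quantities $J_w$, $Y$, $\mu=\mu_s$, $\chi=\chi_s$, $A_s$ and $d=d_s$ refer to $H^\flat$. The last three differ by $o(1)$ from their values at $H$. For $|\zeta|\le\varrho:=T^{-0.05}$ and $|w|\le L^2$, the Jacobians change by bounded factors and the bounces move by $T^{-0.05+o(1)}$.

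Choose $n_0\asymp L$ so large that $|w|\ge n_0/2$ implies $J_w\ge T^{10}$ and $\ell_w\ge10L/\chi$. A \emph{block} is a word of length $n_0$. Let $\mathcal X$ be the space of trigonometric polynomials of degree at most $T^{0.001}$, and let $\pi$ be the orthogonal projection onto $\mathcal X$. For a block $v$ put
\begin{gather*}
\varphi_v(y)=\min_x\ell_{v_1\dots v_{n_0}}(x,y)-\ell_v,\\
\cE_v=M_{v_{n_0}v_{n_0-1}}\widehat M_{v^\circ}e^{-i\lambda\varphi_v}\big|_{\mathcal X},\qquad
\cF_v=\pi\,\eta_ve^{i\lambda\varphi_v}M_{v_1v_0}.
\end{gather*}
The cutoff $\eta_v$ equals 1 on the $y$-support of the amplitudes of $\widehat M_{v^\circ}$, and is supported where the ray leaves $\cO_{v_1}$ transversally. By (D3),
\begin{equation}\label{sep}
\ell_{v^\circ}(x,y)-\varphi_v(y)=\min_{y'}\ell_{v_0\dots v_{n_0-1}}(x,y')+O_{C^\infty}(T^{-10}).
\end{equation}
So the kernel of $\widehat M_{v^\circ}e^{-i\lambda\varphi_v}$ does not oscillate in $y$, and Lemma \ref{hat} gives $M_v\equiv\cE_v\cF_v$.

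\begin{lemma}\label{junction}
Let $v,v'$ be blocks, and let $0\le|u|<n_0$ with $vuv'$ defined. For $H\in\cC$,
\begin{equation}\label{junc}
\cF_{v'}M_u\cE_v\equiv e^{i\lambda\mathsf l(\zeta)}\,\mathsf a(\lambda,\zeta).
\end{equation}
Here $\mathsf l$ is a Taylor polynomial of $\ell_{vuv'}-\ell_{v'}$ in $\zeta$, and the matrix $\mathsf a$ is a polynomial in $(\lambda,\lambda^{-1},\zeta)$. Both have bounded degree. For complex $|\lambda|\asymp T$ and $|\zeta|\le\varrho$ we have $\mathsf a=\mathsf a^0+O(T^{-0.04}J_{vu}^{-1/2})$, where
\[
\mathsf a^0g=c_*\Big(\int a_{v^\circ,0}(x_*,y)g(y)\,dy\Big)\pi\delta_{y_*},\qquad |c_*|\asymp J_u^{-1/2}.
\]
The points $x_*,y_*$ are those of the trajectory $vuv'$ at the end of $v^\circ$ and at the start of $v'^\circ$, for $\zeta=0$.
\end{lemma}
\begin{pf}
The factor $\pi\eta_{v'}e^{i\lambda\varphi_{v'}}$ only sees rays which go on to another obstacle. As in Lemma \ref{hat}, we may thus replace every $M$ by $\widehat M$. Insert (\ref{wkb}) and (\ref{sep}), and apply stationary phase in the two variables near $x_*$ and $y_*$. The critical value is $\ell_{vuv'}-\ell_{v'}$, and the leading term at $\zeta=0$ is $\mathsf a^0$. Each derivative in $\zeta$ costs at most $T^{0.001+o(1)}$. So Taylor expansions of fixed order have negligible remainders for $|\zeta|\le\varrho$.
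\end{pf}

If $s<1$, call a word $w$ \emph{slow} if $T\le J_w\le C_0T$ and $\ell_w\ge L/\chi$, where $C_0$ is a large constant. If $s=1$, no word is slow. By (\ref{gibbs}), there are $O(T^d)$ slow words.

We define two matrices on $\bigoplus_v\mathcal X$, using the right side of (\ref{junc}).
\begin{itemize}
\item $\sM_{v'v}$ is the term with trivial $u$. It is replaced by 0 if a slow subword of $vv'$ ends after $v$.
\item $\sS_{v'v}$ is the sum of the terms over those $u$ for which no slow subword of $vu$ ends after $v$.
\end{itemize}
Let $\cE$ be the row $(\cE_v)$ and $\cF$ the column $(\cF_v)$. Put $Q=M^{n_0}$ and $S=\sum_{i<n_0}M^i$.

\begin{prop}\label{grushin}
Let $H\in\cC$ and $\tau\in[T,2T]$. On the rectangle $|\re\lambda-\tau|\le2L$, $-A-1\le\im\lambda\le c_0+1$, we have
\begin{gather*}
Q=\cE\cF+E,\qquad (1-Q)\cE'=\cE(1-\sM-\sE)-R,\qquad
\cF S\cE'=\sS+\sE'+R'.
\end{gather*}
All these families are holomorphic and $O(T^C)$. The operators $E,\sE,\sE'$ and $\cE'-\cE$ are negligible, and $R,R'$ have rank at most $T^dL^C$.
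\end{prop}
\begin{pf}
The first identity follows from $M_v\equiv\cE_v\cF_v$. Column $v$ of $Q\cE-\cE\sM$ is, up to a negligible error, the sum of $M_{v'}\cE_v$ over the deleted $v'$. Group these terms by the first position $i$ in $v'$ at which a slow subword ends, and by the shortest such subword $w$. The letters after position $i$ are free. Hence, for all columns at once, the group has the form $X\widehat M_{w^\circ}X'$ up to a negligible error, with $X,X'=O(T^C)$.

By Lemmas \ref{rank} and \ref{proj},
\[
Q\cE-\cE\sM=R+E_1,\qquad R=\Pi(Q\cE-\cE\sM),
\]
where $E_1$ is negligible and $\Pi$ has rank at most $T^dL^C$. The second identity then holds with $\cE'=\cE+(1-E)^{-1}E_1$ and $\sE=\cF(1-E)^{-1}E_1$. The same grouping, applied to $\cF S\cE-\sS$, gives the third.
\end{pf}

For $\im\lambda\ge0$, the norms of $Q,\cE,\sM,R$ are $O(T^{C-c\,\im\lambda})$ up to negligible terms, and $\cF=O(T^C)$. These exponents $C$ do not depend on $\im\lambda$. We enlarge $c_0$ so that $\|\sM\|$ and $\|R\|\|\cF\|$ are $O(T^{-2})$ for $\im\lambda\ge c_0-1$.

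The entries of $\sM^p$ and $\sS\sM^p$ are sums over words $w$ with prescribed first and last blocks. We only need $p\le L^{0.01}$. By Lemma \ref{cross}, the phases add up to $\ell_w-\ell_{v'}+O(pT^{-10})$, where $v'$ is the last block. Adding a Taylor polynomial of $\ell_{v'}$ gives a real polynomial $\mathsf l_w(\zeta)$ of bounded degree. By interpolation, $\mathsf l_w-\ell_w=O(T^{-4})$ in $C^1$ on the real ball $|\zeta|\le\varrho/2$.

Since the $\mathsf a^0$ have rank one, a product of consecutive factors $\mathsf a^0$ has norm at most $T^{0.001}C^pJ^{-1/2}$, with $J$ the corresponding Jacobian. Expanding in the errors, we get the same bound for the factors $\mathsf a$.

Finally, in such a word, consider a subword $u$ whose end lies in the range where slow subwords have been excluded. If $\ell_u\ge L/\chi$, then $J_u\ge T$, since otherwise $u$ would extend backwards to a slow word. Therefore
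\begin{equation}\label{fast}
L/\chi\le\ell_u\le L/\chi+C\quad\Longrightarrow\quad Y(u)\le C\qquad(s<1).
\end{equation}

\section{Oscillating sums over trajectories}\label{s6}

All words now have length at most $L^{1.05}$. To a pair or a quadruple of words we attach the phase
\[
\Delta=\mathsf l_{w^1}-\mathsf l_{w^2}\qquad\text{or}\qquad\Delta=\mathsf l_{w^1}-\mathsf l_{w^2}+\mathsf l_{w^3}-\mathsf l_{w^4}.
\]
We say that it \emph{oscillates} if there is a unit direction $f$ in $\zeta$-space with
\[
|\partial_f\Delta(0)|\ge T^{-0.8},\qquad
|\partial_f\Delta(\zeta)|\le T^{0.01}|\partial_f\Delta(0)|\quad\text{for real }|\zeta|\le\varrho/2 .
\]
We will check this with (\ref{var}), taking for $f$ a Gevrey bump function at a scale $e^{-O(m)}$. This is allowed, because the Fourier tail of such a function beyond $\exp(L^{0.95})$ is $O(T^{-\infty})$.

\begin{lemma}\label{osc}
Suppose that $\Delta$ oscillates and $\tau\asymp T$. Let $a(\zeta)$ be holomorphic and bounded by $e^{L^2}$ for $|\zeta|\le\varrho$. Then $\E\,a\,e^{i\tau\Delta}=O(\exp(-T^{0.02}))$.
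\end{lemma}
\begin{pf}
The polynomial $\partial_f\Delta$ has bounded degree. So it equals $(1+o(1))\partial_f\Delta(0)$ on the complex ball $|\zeta|\le2T^{-0.08}$. Shift each chord parallel to $f$ by $\pm iT^{-0.1}f$, with the sign of $\partial_f\Delta(0)$. The modulus of the Gaussian density changes by a bounded factor, and $\im\tau\Delta\ge cT^{0.1}$ on the shifted chord. On the two joining segments $\im\tau\Delta\ge0$, and the density contains the factor $\exp(-T^{0.04}/2)$. The dimension is $T^{o(1)}$, so the claim follows.
\end{pf}

There are at most $e^{L^2}$ quadruples. We may therefore drop all oscillating terms from the moments below.

\begin{lemma}\label{mult}
Given $w^1$, at most $e^{L^{0.2}}$ words $w^2$ form a non-oscillating pair with it. Given $(w^1,w^3)$, at most $e^{L^{0.2}}$ pairs $(w^2,w^4)$ complete a non-oscillating quadruple.
\end{lemma}
\begin{pf}
Suppose that a reflection point of $w^2$ or $w^4$ is farther than $e^{-m}$ from all those of $w^1$ and $w^3$. For a bump $f\ge0$ around it, all terms in (\ref{var}) have the same sign. Then $c\le|\partial_f\Delta|\le L^2$, and $\Delta$ oscillates.

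Otherwise, by (D2), $cm$ consecutive letters of $w^2$ or $w^4$ are determined by naming two reflection points of $w^1,w^3$. This leaves $L^{O(L^{1.05}/m)}$ possibilities.
\end{pf}

The relation is symmetric. For amplitudes $c_w$ as in Lemma \ref{osc}, with values in any Hilbert space, we deduce
\begin{equation}\label{second}
\E\Big\|\sum_wc_we^{i\tau\mathsf l_w}\Big\|^2\le e^{L^{0.2}}\sum_w\sup\|c_w\|^2+O(\exp(-T^{0.01})).
\end{equation}

For fourth moments we restrict the words. Define the \emph{tips} $\omega_-=(13)^m2$ and $\omega_+=3(12)^m$, written as plain strings of letters. Consider words $w=\omega_-\dot w\,\omega_+$, and call $\dot w$ the \emph{core}. A bounce is \emph{inner} if it is more than $4m$ steps from both ends. We call $w$ \emph{simple} if
\begin{itemize}
\item its inner reflection points are pairwise at least $e^{-m}$ apart for $\zeta=0$, and
\item the tips and their reversals occur nowhere else in $w$.
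\end{itemize}
Suppose that two simple words, possibly reversed, follow each other from an inner bounce. Then either they separate by a letter, or they end together with the same orientation.

\begin{lemma}\label{simple}
The sum of $\mu(\dot w)$ over the non-simple words with $|w|\ge n_0$ is at most $e^{-cm}$.
\end{lemma}
\begin{pf}
Another occurrence of a tip prescribes $m$ letters of the core, so it has probability at most $e^{-cm}$.

Next take inner indices $i<j$. Fix the letters between them, and a large bounded number of letters on either side. This determines $\theta_i$ and $\theta_j$ up to a small error. After reversing time if necessary, $\cos\theta_j\le(1+c')\cos\theta_i$ with $c'$ small. Fix also all earlier letters. The remaining trajectories lie on one dispersing front, whose width grows by a factor at least $1+c$ during each flight. In arclength, this gives $|dx_i/dx_j|\le(1+c')/(1+c)<1$.

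So $|x_i-x_j|\le e^{-m}$ confines $x_j$ to an interval of length $O(e^{-m})$. By (D2), this prescribes the next $cm$ letters. Sum over $i$, $j$ and $|w|$.
\end{pf}

An \emph{encounter} of $(w^1,w^3)$ is a maximal common subword of $w^3$ and of $w^1$ or $\bar w^1$, taken with its positions, whose Jacobian is at least $T^{2/3}$.

\begin{lemma}\label{switch}
Consider a non-oscillating quadruple of simple words. Assume that $w^2,w^4$ have the same first blocks as $w^1,w^3$ in some order, and likewise for the last blocks. Let $w\in\{w^2,w^4\}$ and $\{w',w''\}=\{w^1,w^3\}$. Suppose that $w$ follows $w'$ or $\bar w'$ along a word of Jacobian at least $T^{0.7}$, and then separates from it by a letter.

Then $w$ follows $w''$ or $\bar w''$ on both sides of the separation point, for a Jacobian at least $T^{0.7}$ or until both end. In particular, an encounter ends at this point.
\end{lemma}
\begin{pf}
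By (D2), the non-inner bounces cancel in $\partial_f\Delta$ up to $O(T^{-4})$, so we ignore them. Let $C_3$ be a large constant. By (D2) again, $O(m)$ steps before the separation there are corresponding reflection points $x$ of $w$ and $x'$ of $w'$ at distance $r\asymp e^{-C_3m}$. They are inner, and so are their neighbours.

The second word of $\{w^2,w^4\}$ has a point within $r/10$ of $x'$, since otherwise a bump at $x'$ makes $\Delta$ oscillate. For the same reason, $w''$ has a point $x''$ within $r/10$ of $x$. By simplicity, $x$ and $x''$ are the only points within $r/2$ of $x$.

Take $f_0$ equal to 1 within $r/5$ of $x$ and supported within $r/3$ of $x$, and put $f_1=(\cdot-x)f_0$. At $\zeta=0$, up to $O(T^{-3})$,
\[
|\partial_{f_0}\Delta|=2|\cos\theta-\cos\theta''|,\qquad|\partial_{f_1}\Delta|=2|x-x''|\cos\theta'' .
\]
We have $|\theta|\ge ce^{-m}$, because the two neighbours of $x$ along $w$ are $e^{-m}$ apart. Let $\varepsilon$ be the distance from $(x,\theta)$ to the nearer of $(x'',\pm\theta'')$. One of the two derivatives is at least $ce^{-m}\varepsilon-O(T^{-3})$ at $\zeta=0$. By (D2), the order of magnitude of $\varepsilon$ is fixed by the words. So both derivatives are $O(\varepsilon+T^{-3})$ for $|\zeta|\le\varrho/2$.

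Since $\Delta$ does not oscillate, $\varepsilon\le T^{-3/4}$. The conclusion follows from (D2).
\end{pf}

\section{Proof of Theorem \ref{t1}}\label{s7}

Cut each word contributing to $\sM^p$ into pieces as in (\ref{fast}). This gives $\kappa Y(w)\le C(L+p)$, which also holds for $s=1$, where $\kappa=0$. Now apply (\ref{gibbs}) and (\ref{second}) to the entries of $\sM^p$, and integrate in $\lambda$. By Markov's inequality and the submean inequality on discs of radius $L^{-2}$, with probability at least $1-T^{-1}$,
\begin{equation}\label{powers}
\|\sM(\lambda)^p\|\le T^{C-cp(\im\lambda+A_s)}\qquad
(p\le L^{0.01},\ \lambda\in\mathcal R_T,\ \im\lambda\ge-A_s).
\end{equation}

Suppose that $A<A'<A_s$ on $\cC$, with $A'\le A+1$. For a fixed large $p$, (\ref{powers}) gives $\|\sM^p\|\le1/2$ when $\im\lambda\ge-A'$. Hence $(1-\sM-\sE)^{-1}=O(T^C)$ there. Put $X=(1-\sM-\sE)^{-1}\cF(1-E)^{-1}$. By Proposition \ref{grushin},
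\[
(1-M)\,S\big((1-E)^{-1}+\cE'X\big)=1-RX .
\]
The resonances are therefore zeros of $\det(1-RX)$, with at least the same multiplicity.

If $s=1$, we may take $R=0$, and there are no zeros. If $s<1$, then $\log|\det(1-RX)|\le T^dL^C$, and the determinant is $1+o(1)$ on $\im\lambda=c_0$. Jensen's formula bounds the number of resonances with $\im\lambda>-A$ in each unit window by $T^dL^C$.

The probabilities of failure are summable over dyadic $T$. We apply the Borel--Cantelli lemma for rational $s$ and $A$, and use the continuity of (\ref{param}). This proves (a), and (b) for $A<A_\delta$. For $A\ge A_\delta$, (b) follows from (\ref{nsz}).\hfill$\square$

\section{Estimate of the probability that the propagator has small rank}\label{s8}

Let $\delta<s<1$. We have to beat the rank $T^dL^C$ of the correction, and the trajectories which dominate the remaining sum are not numerous enough for this. We therefore test the sum against a family of slightly more unstable trajectories, whose excess instability grows with time.

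Put $K=(K_0\log L)^{1/2}$, so that $K/K_0\to\infty$ and $K=o(\log L)$. Let
\[
y(i)=m_1(e^{\Gamma i/L}-1),
\]
where $\Gamma$ is a large constant chosen below. For $i\le KL$ we have $y(i)\le L^{0.6+o(1)}$ and $y'(i)\le L^{-0.4+o(1)}$. This is the reason for the condition $\rho_k=o(\log\log|k|)$.

\begin{lemma}\label{family}
There are a time $t\asymp KL$ and a set $\cB$ of simple words with $|\dot w|=\lfloor KL\rfloor$ such that $\sum_{\cB}\mu(\dot w)\ge e^{-m_0}$. Each $w\in\cB$ satisfies $|\ell_w-t|\le1$ and
\begin{equation}\label{track}
|Y(a)+y(|a|)|\le m_0\quad\text{for every prefix $a$ of }\dot w .
\end{equation}
\end{lemma}
\begin{pf}
Build the core from pieces of $\lfloor L^{1/2}\rfloor$ letters. Whatever the past, (D4) shows that each of the events $Y\ge L^{1/5}$ and $Y\le-L^{1/5}$ on the next piece has conditional probability at least $c$. On one piece $y$ changes by $L^{0.1+o(1)}$. If we always choose the sign that moves $Y+y$ towards 0, then $Y+y$ stays $O(L^{1/2})$. This has probability at least $\exp(-CKL^{1/2})$. Remove the non-simple words by Lemma \ref{simple}, and choose $t$ by the pigeonhole principle.
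\end{pf}

From now on, we keep only the columns $v$ which are first blocks of words of $\cB$, and the rows $v'$ which are last blocks of such words. To a block matrix $X$ we attach the scalar matrix
\[
[X]_{v'v}=c_Te^{i\lambda\mathsf l_{v'}}J_{v'}^{-1/2}\int X_{v'v}\,\pi\delta_{x_1(v)} .
\]
Here $\mathsf l_{v'}$ is the Taylor polynomial of $\ell_{v'}$, and $x_1(v)$ is taken at $\zeta=0$. The constant $c_T=\prod_\pm J_{\omega_\pm}^{1/2}e^{-A_s\ell_{\omega_\pm}}$ removes the weight of the tips. With $C_4$ a large constant, define
\begin{equation}\label{G}
G=e^{A_st}\sum_{p\le C_4K}\int_{\tau-iA_s+[-L,L]}e^{-it\lambda-(\lambda-\tau)^2}\,[\sS\sM^p]\,d\lambda .
\end{equation}
Let $\tau$ be random and independent of $\zeta$, where $\tau/T$ has a fixed smooth density supported in $[1,2]$.

\begin{prop}\label{main}
With probability at least $1-e^{-\sqrt L}$ in $(\zeta,\tau)$, the matrix $G$ is at Hilbert--Schmidt distance more than $T^{-1}$ from every matrix of rank at most $T^de^{m_1/8}$.
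\end{prop}
\begin{pf}
\emph{Step 1: the amplitudes.}
By Lemma \ref{junction}, the term of a word $w$ in $[\sS\sM^p]$ is $e^{i\lambda\mathsf l_w}a_w^0(1+O(T^{-0.03}))$, for complex $|\lambda|\asymp T$ and $|\zeta|\le\varrho$. The constant $a^0_w$ comes from multiplying the rank one operators $\mathsf a^0$, so $|a_w^0|=e^{O(K)}c_TJ_w^{-1/2}$. Thus $G_{v'v}=\sum g_we^{i\tau(\mathsf l_w-t)}$, and (\ref{gibbs}) gives
\begin{equation}\label{g}
|g_w|^2\le e^{CK}\mu(\dot w)e^{\kappa Y(\dot w)} .
\end{equation}
The derivatives $(T\partial_\tau)^kg_w$ obey the same bound. When $|\ell_w-t|\le1$, the Gaussian integral also gives the reverse inequality, with $e^{-CK}$.

By (\ref{track}), the cores of $\cB$ have no slow subwords. So all words of $\cB$ occur in $G$.

Let $w$ be any word occurring in $G$, and let $a$ be a prefix of $\dot w$ which ends no later than the start of the last block. Remove pieces as in (\ref{fast}) from the end of $a$, until what remains lies in the first block, where (\ref{track}) holds. This gives
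\begin{equation}\label{prefix}
Y(a)\le m_0+CK\le2m_0 .
\end{equation}
Applying (\ref{track}) to the last block too, we get $Y(\dot w)\le5m_0$.

Write $G=G_1+G_2$, where $G_1$ is the sum over the simple words. Define the test matrix
\[
B_{v'v}=\sum_{w\in\cB}\tilde g_we^{i\tau(\mathsf l_w-t)},\qquad \tilde g_w=e^{-\kappa Y(\dot w)}g_w,
\]
where the sum is over the words with end blocks $v,v'$. By (\ref{second}), Lemma \ref{simple} and Markov's inequality, outside an event of probability $e^{-m_1}$,
\begin{equation}\label{small}
\|B\|_{\HS}\le e^{L^{0.7}},\qquad\|G_2\|_{\HS}\le e^{-cm}.
\end{equation}

\emph{Step 2: the cost of encounters.}
Below, $w^1,w^4$ are words of $G_1$, and $w^2,w^3\in\cB$. We claim that for $k=1,2$, the sum of $\sup|g_{w^1}\tilde g_{w^3}|^2$ over the pairs with at least $k$ encounters is at most $T^{-2kd/3+o(1)}$.

Two distinct encounters overlap in $w^3$ by at most $O(m)$ letters. Otherwise $w^1$ would have two inner reflection points closer than $e^{-m}$. After trimming, we get $k$ disjoint subwords of $\dot w^3$, each of Jacobian at least $T^{2/3-o(1)}$. Given $w^1$, there are $L^C$ choices for these subwords and their positions. By (\ref{gibbs}) and (\ref{track}), each has $\mu$-measure at most $T^{-2d/3+o(1)}$. The claim follows from (\ref{g}).

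Now consider the non-oscillating quadruples in which both $(w^1,w^3)$ and $(w^4,w^2)$ have at least $k$ encounters. By Lemma \ref{mult} and $2xy\le x^2+y^2$, the sum of $\sup|g_{w^1}\tilde g_{w^2}\tilde g_{w^3}g_{w^4}|$ over them is at most
\begin{equation}\label{enc}
T^{-2kd/3+o(1)} .
\end{equation}

\emph{Step 3: the trace.}
The diagonal terms of $\mathrm{tr}\,B^*G_1$ add up to at least $e^{-CK-m_0}$. In the second moment of the other terms, $w^1\ne w^2$ have the same end blocks, and so do $w^3\neq w^4$. By Lemma \ref{switch}, and by its version with the two pairs exchanged, both $(w^1,w^3)$ and $(w^4,w^2)$ have an encounter. By (\ref{enc}), with probability $1-T^{-c}$,
\begin{equation}\label{trace}
|\mathrm{tr}\,B^*G_1|\ge e^{-2m_0}.
\end{equation}

\emph{Step 4: the Hilbert--Schmidt norm.}
In $\E\|B^*G_1\|_{\HS}^2$, the word $w^2$ has the first block of $w^3$ and the last block of $w^1$. The word $w^4$ has the first block of $w^1$ and the last block of $w^3$. By (\ref{enc}), the terms where both pairs have at least two encounters contribute at most $T^{-4d/3+o(1)}$.

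Suppose that $(w^1,w^3)$ has at most one encounter. The case of $(w^4,w^2)$ is symmetric. We show that
\begin{equation}\label{cr}
w^1=a'cb,\qquad w^2=acb,\qquad w^3=acb',\qquad w^4=a'cb',
\end{equation}
where $c$ is the encounter.

If $w^1$ and $w^3$ have the same last block, the encounter contains it. By Lemma \ref{switch}, no separation can then occur. So $w^2=w^3$, $w^4=w^1$, and (\ref{cr}) holds with $b,b'$ trivial.

Otherwise $w^2$ leaves $w^3$. By Lemma \ref{switch}, it does so at the end of the encounter, and continues along $w^1$ or $\bar w^1$. A second separation would need a second encounter. So the two end together, and the tips exclude $\bar w^1$. The same argument applies to $w^4$, and (\ref{cr}) follows.

We next average in $\tau$. If $a,a'$ or $b,b'$ are trivial, then $|c|\ge n_0$. If not, $|\Delta|\asymp J_c^{-1}$ whenever $J_c\le T$, by Lemma \ref{cross}. In both cases, $n$ integrations by parts gain a factor $\min(1,J_c/T)^n$. Remove the tips from $a,a',b,b',c$. By (\ref{g}), the term (\ref{cr}) is at most
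\[
e^{CK}\mu(a)\mu(a')\mu(b)\mu(b')\mu(c)\cdot e^{\kappa(Y(a')-Y(a))}\,\mu(c)\min(1,J_c/T)^n .
\]
The product of the first five measures has total sum at most $L^C$.

Let $\hat c$ be a subword of $\dot w^3$ which starts at the end of $a$ and has $J_{\hat c}\asymp T$. It exists because $cb'$ contains the last block, apart from its tip. For $n$ large, $\mu(c)\min(1,J_c/T)^n\le C\mu(\hat c)$. Put $i=|a|$, and note that $|\hat c|\ge c_1L$ for some $c_1>0$. The word $a'$ ends no later than the start of the last block, so (\ref{prefix}) applies to it. With (\ref{gibbs}) and (\ref{track}), we obtain
\[
e^{\kappa(Y(a')-Y(a))}\mu(\hat c)\le T^{-d}\exp\Big(\kappa\,y(i)-|P(s)|\big(y(i+c_1L)-y(i)\big)+Cm_0\Big).
\]
Choose $\Gamma$ such that $|P(s)|(e^{c_1\Gamma}-1)\ge\kappa+1$. This is possible because $s>\delta$. The exponent is then at most $-m_1+Cm_0$. Hence $\E\|B^*G_1\|^2_{\HS}\le T^{-d}e^{-m_1/2}$, and with probability at least $1-e^{-m_1/4}$,
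\begin{equation}\label{hs}
\|B^*G_1\|_{\HS}^2\le T^{-d}e^{-m_1/4}.
\end{equation}

\emph{Step 5: conclusion.}
Suppose that $G$ is within $T^{-1}$ of a matrix of rank $r\le T^de^{m_1/8}$. By (\ref{small}), $B^*G_1$ is within $e^{-cm}$ of a matrix of rank at most $r$ in trace norm. Then (\ref{hs}) gives
\[
|\mathrm{tr}\,B^*G_1|\le\sqrt r\,\|B^*G_1\|_{\HS}+e^{-cm}\le2e^{-m_1/16},
\]
which contradicts (\ref{trace}).
\end{pf}

\section{Proof of Theorem \ref{t2}}\label{s9}

Assume that $\delta<s<1$ and $A_s<A'<A$ on $\cC$. Apply Fubini's theorem and Markov's inequality to Proposition \ref{main}. Except on an event whose probability is summable over dyadic $T$, if $H\in\cC$ then the bound of Proposition \ref{wegner} holds, (\ref{powers}) holds, and the conclusion of Proposition \ref{main} holds for a set of $\tau\in[T,2T]$ of measure at least $cT$.

Fix such a $\tau$. Let $n(\tau)$ be the number of resonances with $|\re\lambda-\tau|\le2L$ and $\im\lambda>-A$. We compute in two ways the matrix
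\[
U=e^{A_st}\int_{\tau+ic_0+[-L,L]}e^{-it\lambda-(\lambda-\tau)^2}\,[\cF Z\cE]\,d\lambda .
\]

First deform the contour around a rectangle whose bottom side lies between $\im\lambda=-A$ and $\im\lambda=-A'$, keeping a distance $T^{-C}$ from the resonances. On this contour, Proposition \ref{wegner} and the subharmonicity of $\|Z\|^{1/2}$ give $\|Z\|\le T^{K_0+C}$. The lateral parts contribute $O(e^{-cL^2})$. The bottom side contributes $O(T^{K_0+C}e^{-(A'-A_s)t})$. This is $O(T^{-\infty})$, because $t\asymp KL$ and $K/K_0\to\infty$. By the Gohberg--Sigal factorization \cite{GS}, the rank of each residue is at most the multiplicity of the resonance. So $U$ is within $O(T^{-\infty})$ of a matrix of rank at most $n(\tau)$.

Next, $Z=S(1-Q)^{-1}$. Near $\im\lambda=c_0$, Proposition \ref{grushin} gives
\[
\cF Z\cE=(\sS+\sE')(1-\sM-\sE)^{-1}+(R'+\cF ZR)(1-\sM-\sE)^{-1}.
\]
By Lemma \ref{proj} with $\varepsilon=0$, the contribution of the second term to $U$ has rank at most $T^dL^C$, up to $O(e^{-cL^2})$.

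Expand the first term in a Neumann series. The powers $p>C_4K$ contribute $O(T^{-\infty})$ if $C_4$ is large. Move the remaining finite sum to $\im\lambda=-A_s$. On that line $e^{A_st}|e^{-it\lambda}|=1$, and $\|\sM^p\|\le T^C$ uniformly in $p$ by (\ref{powers}). Hence the terms containing $\sE$ or $\sE'$ have a negligible sum. What is left is the matrix $G$ of (\ref{G}).

Thus $G$ has rank at most $n(\tau)+T^dL^C$, up to a negligible error. By Proposition \ref{main},
\[
n(\tau)\ge T^d\big(e^{m_1/8}-L^C\big)\ge T^d .
\]
Integration in $\tau$ gives $N_A(3T)\ge cT^{1+d}/L$. By the Borel--Cantelli lemma and the monotonicity of $N_A$, almost surely on $\{H\in\cC\}$,
\[
\liminf_{T\to\infty}\frac{\log N_A(T)}{\log T}\ge1+d_s ,
\]
where $T$ now runs through all real values. This holds simultaneously for all rational $s$ and $A$ with $\delta<s<1$ and $A>A_s$. For $A>\gamma/2$, the supremum of the corresponding $d_s$ is $d(A)$. Theorem \ref{t1}(b) gives the opposite inequality.\hfill$\square$

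\end{document}
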